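\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\vp}{\varphi}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cS}{\mathcal S}
\newcommand{\fX}{\mathfrak X}
\newcommand{\hG}{\widehat G}
\newcommand{\hH}{\widehat H}
\newcommand{\hT}{\widehat T}
\newcommand{\tG}{\widetilde G}
\newcommand{\tf}{\tilde f}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\disc}{\mathrm{disc}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
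\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\PGSO}{PGSO}

\title{The local Langlands conjecture for the $p$-adic triality group ${}^3D_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $E/F$ be a cyclic cubic extension of $p$-adic fields, with $p$ arbitrary, and let $G$ be the associated adjoint group of type ${}^3D_4$. We prove the local Langlands conjecture for $G$ in its refined form. The $L$-packets are parameterized by the irreducible representations of their $S$-groups. The tempered ones are stable, contain exactly one generic member, and satisfy all endoscopic character identities. The packets are constructed by cubic base change to $\PGSO_8$, and their internal structure is obtained from Brauer's characterization of characters. Restriction gives a correspondence for the simply connected group.
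\end{abstract}
\maketitle

\section{Introduction}

Our goal is the local Langlands conjecture (LLC) for groups of type ${}^3D_4$ over a finite extension $F$ of $\mathbb Q_p$, with no condition on $p$. For a quasi-split group $G$, the conjecture asks for a surjection with finite fibers
\[
\mathcal L:\Pi(G)\longrightarrow\Phi(G)
\]
from irreducible representations to $L$-parameters. Its refined form asks for bijections $\rho\mapsto\pi_\rho$ from $\Irr(\cS_\vp)$ to the fibers $\Pi_\vp$, such that for tempered $\vp$
\begin{equation}\label{eci}
\Theta_{\vp,s}=\sum_{\rho\in\Irr(\cS_\vp)}\operatorname{tr}\rho(s)\,\Theta_{\pi_\rho}.
\end{equation}
Here $s$ is a semisimple element centralizing $\vp$, and $\Theta_{\vp,s}$ is the transfer of the stable character attached to $\vp$ on the endoscopic group determined by $(\vp,s)$.

The LLC was obtained by restriction from a larger group for $\SL_n$ and its inner forms \cite{gk,hs}, for $\Sp_4$ \cite{gt}, and by Choiy for $\Sp_{1,1}$ \cite{ch}. Arthur treated the quasi-split classical groups by twisted endoscopy \cite{ar}. Among exceptional groups, Gan and Savin settled $G_2$ \cite{gs}, and Takanashi gave an endoscopic description of their correspondence \cite{ta}. For triality groups, Kaletha's construction covers supercuspidal parameters when $p\geq5$ \cite{ka2}, Mishra constructs a bijection when $p$ is large \cite{mi}, and Gan and Savin construct certain non-tempered Arthur packets \cite{gs2}. To our knowledge, no correspondence was known for $p=2,3$, and there was no $p$ for which \eqref{eci} was known for all tempered parameters.

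We prove the refined conjecture for the adjoint group $G$ of type ${}^3D_4$ and every $p$ (Theorem \ref{main}). The group $\cS_\vp$ is one of
\[
1,\quad (\ZZ/2)^k\ (k\le3),\quad \ZZ/3,\quad (\ZZ/3)^2,\quad S_3,\quad (\ZZ/3)^2\rtimes\ZZ/2,
\]
so non-abelian $S$-groups have to be dealt with. For the simply connected group we obtain the same theorem when $p$ is odd, and a surjective finite-to-one map when $p=2$. In the latter case, two members of one packet can have the same restriction, as Choiy found for $\Sp_{1,1}$, although our group is quasi-split.

The proof has three steps. First, we construct packets by base change to the split group $\PGSO_8$, using the work of Arthur and Xu \cite{xu}. All characters of $\PGSO_8$ are real and the extension has odd degree. This removes every unknown root of unity from the twisted trace formula. Second, we extract from the stable trace formula an integrality statement for small abelian subgroups of $\cS_\vp$. In the spirit of the exceptional characters of Brauer and Suzuki, this statement and a count of Whittaker models force \eqref{eci}. No multiplicity formula for $G$ is needed. Third, a dimension count gives surjectivity.

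Deducing local identities from global multiplicities goes back to \cite{ll,ac,ar}. Triality is used to rigidify representations of $\PGSO_8$ in \cite{gs,cg,ta}. The use of Fargues--Scholze parameters to resolve an ambiguity in Arthur's packets is taken from \cite{pe,dv}.

There are three limitations. We do not treat type ${}^6D_4$, where $E/F$ is not Galois. The properties in Theorem \ref{main} characterize the singleton discrete packets only up to permutations preserving their lift to $\GL_8(E)$, although the proof specifies one map. Finally, we rely on \cite{ar,mw}, and hence on \cite{ag} and on the twisted weighted fundamental lemma, whose proof is completed in the preprint \cite{hd}. We also use the preprints \cite{dv,ha}.

Sections \ref{s2} and \ref{s3} collect harmonic analysis and group theory. Section \ref{s4} concerns $\PGSO_8$. The packets are constructed in Section \ref{s5}, integrality is proved in Section \ref{s6}, and Section \ref{s7} contains the main theorem and an example.

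\section{Preliminaries}\label{s2}

\subsection{Basic definitions}
Let $E/F$ be cyclic cubic with group $\Gamma=\langle\sigma\rangle$, and let $G$ be the associated quasi-split adjoint group of type $D_4$. Then $G_E=\PGSO_8$ and ${}^LG=\hG\rtimes\Gamma$, where $\sigma$ acts on $\hG=\Spin_8(\CC)$ by a pinned triality $\tau$. The center $Z\simeq(\ZZ/2)^2$ of $\hG$ has $Z^\Gamma=1$. The three representations $r_i:\hG\to\SO_8(\CC)$ are dual to isogenies $f_i:\SO_8\to G_E$.

For a parameter $\vp$ on $W_F\times\SL_2(\CC)$, let $S_\vp$ be its centralizer in $\hG$, let $\cS_\vp=\pi_0(S_\vp)$, and let $\vp_E$ be its restriction to $E$. We call $\vp$ discrete if $S_\vp$ is finite. Parameters of $G_E$ are denoted by $\psi$. The \emph{class} $[\psi]$ is the finite set of $\psi'$ with $r_i\psi'\simeq r_i\psi$ for all $i$. Discreteness depends only on the class.

We identify representations with their characters. An \emph{admissible sum} is a combination of irreducible characters with finitely many terms in each Bernstein component. Since $G$ is adjoint, it has one Whittaker datum up to conjugacy, and we use it to normalize transfer factors. Let $\Wh(\Theta)$ be the sum of the coefficients of the generic representations in a finite sum $\Theta$. If $T$ is a minimal Levi subgroup with relative Weyl group $W$, Rodier's theorem gives
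\begin{equation}\label{wh}
\Wh(\Theta)=|W|^{-1}\lim_{t\to1,\ t\in T(F)}|D(t)|^{1/2}\Theta(t).
\end{equation}

\subsection{Elliptic characters and base change}
Let $\tG=(\Res_{E/F}G_E)\rtimes\sigma$. The base change of a stable character $\Theta$ of $G(F)$ is $\BC(\Theta)(\delta)=\Theta(N\delta)$. It is dual to the transfer of test functions, which defines it on admissible sums. We use the following facts.

(P1) \cite{ar93,ar96,wa,mw} For $G$ and for $\tG$, the span of the tempered characters is the direct sum of the elliptic space $D_\el$ and the properly induced characters. Transfer respects this decomposition. The space $D_\el$ is dual to the cuspidal functions and has a positive definite elliptic norm $\|\cdot\|$. Discrete series are orthonormal. The remaining basis vectors $\Theta_r$ are indexed by discrete series $\Sigma$ of proper Levi subgroups $M$ and regular classes $r$ in their (twisted) $R$-groups. They are orthogonal to each other and to the discrete series, and
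\[
\|\Theta_r\|^2=|\det(1-r\mid\mathfrak a_M)|\cdot|\Theta_r|_0^2,
\]
where $|\cdot|_0^2$ is the sum of the squared absolute values of the coefficients.

(P2) \cite[\S3]{la} A function on $G(F)$ whose regular orbital integrals vanish off the norms is a transfer from $\tG$. This applies to functions supported near $1$, since $N(\gamma\sigma)=\gamma^3$ for $\gamma\in G(F)$.

(P3) \cite{ko,va} For a twisted character $\widetilde\Theta$, the limit \eqref{wh} formed with $|D(t^3)|^{1/2}\widetilde\Theta(t\sigma)$ is the trace of $\sigma$ on Whittaker functionals. We denote it by $\Wh(\widetilde\Theta)$. Thus $\Wh(\BC\Theta)=\Wh(\Theta)$.

Globally, $\dot E/\dot F$ denotes a cyclic cubic extension of number fields with a place $v$ at which it is $E/F$. A place is called inert if it does not split. We use the stabilizations of the discrete parts $I^G_\disc$ and $I^{\tG}_\disc$ of the trace formulas \cite{ar03,mw}. They decompose according to infinitesimal characters and near equivalence classes \cite[\S3.3]{ar}.

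\section{Group structures}\label{s3}

\subsection{Levi subgroups}
The group $W$ is of type $G_2$. Writing $\Res$ for $\Res_{E/F}$, the proper Levi subgroups are
\[
T=\Gm\times\Res\Gm,\qquad(\GL_2\times\Res\Gm)/\Gm,\qquad(\Res\GL_2\times\Gm)/\Res\Gm.
\]
Their LLC and base change follow from those for $\GL_1$ and $\GL_2$. Their characters are stable, and their parameters have connected centralizers. A non-discrete tempered $\vp$ thus corresponds to a conjugacy class of pairs $(M,\Sigma_\vp)$, with $\Sigma_\vp$ a discrete series of a proper Levi subgroup. Let $R_\vp$ be its Knapp--Stein $R$-group.

\begin{lm}\label{rgp}
The groups $R_\vp$ and $\cS_\vp$ have order at most $3$. If $\cS_\vp\ne1$, then $S_\vp^\circ$ is a torus and every $s\in S_\vp\smallsetminus S_\vp^\circ$ has finite centralizer in $S_\vp$. A nonzero elliptic integral combination of constituents of $\Ind\Sigma_\vp$ has $\|\cdot\|^2\geq4$.
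\end{lm}

\begin{proof}
If $M$ is maximal, both groups are subquotients of $W(M)=\{\pm1\}$. Let $M=T$ and $\Sigma_\vp=\chi$. Roots are surjective on rational points, so a reflection $s_\alpha$ fixes $\chi$ exactly when $\chi\circ\alpha^\vee=1$. Both groups are therefore the quotient of $W_\chi$ by its reflection subgroup. They are trivial unless $W_\chi$ consists of rotations. A rotation $w$ of order $6$ is impossible in that case: $1-w$ is an automorphism of the maximal split torus, so $\chi$ would kill the coroots defined over $F$.

For the last claim, an elliptic combination has coefficient sum zero, so $|\cdot|_0^2\ge2$. Moreover $|\det(1-r)|\ge2$ for $r\neq1$.
\end{proof}

\subsection{Endoscopic groups}
Centralizers of semisimple elements in $\hG$ are connected. The element $s$ of an elliptic endoscopic datum comes from a vertex of the triangle of $\tau$-fixed points in the fundamental alcove. Hence there are two proper elliptic data, locally and globally, with $s$ of order $\ell=2,3$:
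\[
\hH_2=\SL_2^4/\mu_2,\qquad \hH_3=(\SL_3\times T')/\mu_3,\qquad T'=\{x_1x_2x_3=1\}.
\]
We have ${}^LH_\ell=\hH_\ell\rtimes\Gamma\subset{}^LG$ and $Z(\hH_\ell)^\Gamma=\langle s\rangle$. The data have no outer automorphisms, and $\iota(G,H_\ell)=1/\ell$. The group $H_\ell$ is the kernel of a character $\nu$ of $H^+_\ell$, where
\begin{align*}
H_2^+&=(\GL_2\times\Res\GL_2)/\{(Nz^{-1},z)\},&\nu(g_0,g)&=\det g_0\cdot N\det g,\\
H_3^+&=(\GL_3\times\Res\Gm)/\Gm,&\nu(g,x)&=\det g/Nx.
\end{align*}
On the dual groups of $H_2^+$ and $H_3^+$, the representation $r_1$ is, respectively,
\begin{equation}\label{r1}
(g_0\otimes g_1^\vee)\oplus(g_2\otimes g_3^\vee),\qquad gx_1\oplus(gx_1)^\vee\oplus x_2/x_3\oplus x_3/x_2.
\end{equation}

Stable characters of $H=H_\ell$ are restrictions of characters of $H^+$ \cite{ll,gk,hs}. The restriction of a discrete series $\eta$ is multiplicity free of length $|X(\eta)|$, where $X(\eta)=\{\chi:\eta\otimes\chi\nu\simeq\eta\}$. Discrete parameters of $H_\ell$ correspond bijectively to pairs $(\vp,s)$ with $s\in S_\vp$ of order $\ell$ and finite centralizer, and then $\Cent(s,S_\vp)/\langle s\rangle\simeq X(\eta)$. We call these \emph{elliptic pairs}. An element of $\hG^\tau$ representing $-1\in W$ shows that $(\vp,s^{-1})$ corresponds to $\eta^\vee$.

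Each $H$ has $T$ as a minimal Levi subgroup. By \eqref{wh} and descent of transfer factors, the transfer of a generic representation of $H^+$ has $\Wh=1$. In particular
\begin{equation}\label{wh1}
\Wh(\Theta_{\vp,s})=1.
\end{equation}
The same holds at places where the cubic extension splits.

The norm identifies twisted classes in $\hG^3$ with classes in $\hG$. So $\tG$ also has three elliptic data, with groups $G,H_2,H_3$. The first two send $\vp$ to $\vp_E$. The third sends it to $\vp_E\cdot b$, for a fixed unitary $b:W_E\to T'$. The results of \cite{ar96} and \cite[I.4, XI]{mw} now read as follows.

(P4) Transfer identifies the sum of the stable elliptic spaces of $G,H_2,H_3$ with $D_\el(G)$, and also with $D_\el(\tG)$. The characters $\Theta_{\vp,s}$ of elliptic pairs are an orthogonal basis of the orthogonal complement of the stable subspace of $D_\el(G)$, and
\[
\|\Theta_{\vp,s}\|^2=\ell\,|X(\eta)|=|\Cent(s,S_\vp)|.
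\]
The map $\BC$ is an isometry on stable elliptic characters. (It is a similitude, and the Steinberg character shows that the factor is $1$.)

\subsection{$L$-parameters}\label{tori}
Let $(\vp,s)$ be an elliptic pair, and suppose that $s\in A\subset S_\vp$ with $A\simeq(\ZZ/\ell)^2$. The corresponding self-twist makes the $\GL_n$-factors of $\eta$ monomial. They are induced from a quadratic extension $K/F$ if $\ell=2$, and from $E$ if $\ell=3$. Hence $\vp$ factors through the $L$-group of an anisotropic maximal torus $T_\ell\subset H_\ell$. This torus has cyclic splitting field $KE$ or $E$, and $A$ is the group of Galois invariants of $\hT_\ell$.

\begin{lm}\label{gal}
\begin{itemize}
\item[(a)] A discrete $\sigma$-invariant $\psi$ extends to $F$. A discrete $\vp$ is the only extension of $\vp_E$.
\item[(b)] For discrete $\vp$, the group $S_\vp$ belongs to the list in the introduction.
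\item[(c)] If moreover $S_\vp$ is non-abelian or is $(\ZZ/2)^3$, then $[\vp_E]=\{\vp_E\}$.
\end{itemize}
\end{lm}

\begin{proof}
(a) Extensions of $\psi$ correspond to splittings of an extension of $\Gamma$ by $S_\psi$. The group $\pi_0(S_\psi)$ is a $2$-group, as one sees in $\SO_8$. By Sylow's theorems, splittings exist and are conjugate modulo $S_\psi^\circ$. If $\vp$ is discrete, its splitting acts on $S_\psi^\circ$ with finitely many fixed points. Then $S_\psi^\circ$ is a torus, and all elements in the component of the splitting are conjugate.

(b) Every $s\ne1$ gives an elliptic pair, so it has order $2$ or $3$. Since $|X(\eta)|\le4$ for $H_2$ and $|X(\eta)|\le3$ for $H_3$, the Sylow subgroups have orders at most $8$ and $9$. The $3$-elements lie in the torus $S_{\vp_E}^\circ$, so they form a normal subgroup. As there is no element of order $6$, every involution inverts this subgroup. This gives the list.

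(c) Put $\psi=\vp_E$. We claim that each $r_i\psi$ contains a character of order at most $2$. If $S_\vp=(\ZZ/2)^3$, its involutions have trace zero in $r_i$. So $r_i|S_\vp$ is the regular representation, and its eigenlines give such characters. Otherwise $\psi$ lands in $\hH_3$, and an involution in $S_\vp$ inverts $s$ and hence $T'$. It exchanges the lines $x_2/x_3$ and $x_3/x_2$ in \eqref{r1}, which proves the claim.

After twisting by a homomorphism to $Z$, both $r_1\psi$ and $r_2\psi$ fix anisotropic vectors. Then every member of $[\psi]$ can be conjugated into $G_2(\CC)$. Homomorphisms from a compact group to $G_2(\CC)$ are determined up to conjugacy by their $7$-dimensional representation \cite{gr,lar}.
\end{proof}

\section{$L$-packets for $\PGSO_8$}\label{s4}

\subsection{Local packets}
Let $\theta$ be the outer involution associated with $f_1$.

\begin{pro}\label{split}
Over any $p$-adic field, the tempered dual of $\PGSO_8$ is partitioned into nonempty finite sets $\Pi_\psi$, indexed by tempered parameters, with the following properties.
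\begin{itemize}
\item[(a)] The indexing respects discreteness, parabolic induction, twisting by characters, and automorphisms of the group and of the field.
\item[(b)] The sums over the $\Pi_\psi$ are a basis of the stable tempered virtual characters.
\item[(c)] The pullback of $\Pi_\psi$ by $f_i$ is, modulo the outer automorphism, Arthur's packet of $r_i\psi$. The cardinality of $\Pi_\psi$ is a power of $2$, and exactly one member is generic.
\end{itemize}
\end{pro}

\begin{proof}
We recall the results of Xu \cite[Theorem 1.2 and \S4]{xu}. The $\theta$-orbits of representations above one tempered packet of $\SO_8$ are partitioned into packets satisfying (c) for $i=1$. These satisfy (b) for $\theta$-invariant virtual characters. Quadratic characters permute them transitively, with the same stabilizer as for the $\theta$-orbit of a lift $\psi$ of the parameter. If $\psi^\theta\simeq\psi$, all their members are $\theta$-invariant.

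The Fargues--Scholze parameter \cite{fs} is compatible with induction, twisting, isogenies and isomorphisms. For $\SO_8$ it is the semisimplification of Arthur's parameter, up to $\theta$ \cite{dv}. A tempered parameter is determined by its semisimplification. So the Fargues--Scholze parameter of a tempered representation of $\PGSO_8$ comes from a unique tempered $\psi$. Let $\Pi_\psi$ be the fiber.

The part of a stable virtual character with given Fargues--Scholze parameter is stable \cite[Theorem 1.1]{ha}. Hence each of Xu's packets lies over one orbit $\{\psi,\psi^\theta\}$. Equality of stabilizers makes this a bijection between packets and orbits. Whether or not $\psi^\theta\simeq\psi$, the set $\Pi_\psi$ maps bijectively to Xu's packet. For (b), take the $\psi$-part of a stable character and symmetrize it under $\theta$. Triality gives (c) for $i=2,3$.
\end{proof}

Over any local field of characteristic zero, a strongly regular element of $\PGSO_8$ is rationally conjugate to its inverse. Indeed, identify the quadratic space with the \'etale algebra generated by a maximal torus of $\mathrm{GSO}_8$. The involution of this algebra is an isometry of determinant $(-1)^4$, and it inverts the torus modulo scalars. So all unitary characters are real.

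Complex conjugation therefore permutes the three extensions of a $\sigma$-invariant irreducible unitary $\Pi$ to $G(E)\rtimes\Gamma$, and it fixes exactly one. Let $\widetilde\Pi$ be the resulting real twisted character. For $\sigma$-invariant $\psi$ put
\[
w_\psi=\sum_{\Pi\in\Pi_\psi^\sigma}\widetilde\Pi,\qquad \widetilde D_\psi=\bigoplus_{\Pi\in\Pi_\psi^\sigma}\CC\,\widetilde\Pi.
\]
A real cube root of unity is $1$. So (P3) gives
\begin{equation}\label{whw}
\Wh(w_\psi)=1.
\end{equation}
For non-discrete tempered $\vp$ we obtain in the same way
\begin{equation}\label{bcind}
\BC(\Ind\Sigma_\vp)=w_{\vp_E}.
\end{equation}
Indeed, the left side is the twisted character of an extension of $\Ind\Sigma_{\vp,E}=\bigoplus_{\Pi\in\Pi_{\vp_E}}\Pi$. It is real because $\gamma$ and $\gamma^{-1}$ are stably conjugate in $G$.

\subsection{Global packets}

\begin{lm}\label{loc}
Let $\Pi$ occur in $I^{\tG}_\disc$, with near equivalence class $C$. Suppose that each $r_i(C)$ is the class of an isobaric sum $\Psi_i$ of unitary cuspidal representations, with $\Psi_{i,v}$ tempered. Then $\Pi_v$ lies in a packet $\Pi_\psi$ such that $r_i\psi$ is the parameter of $\Psi_{i,v}$.
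\end{lm}

\begin{proof}
The representation $\Pi$ is a constituent of one induced from the discrete spectrum of a Levi subgroup. By restriction of automorphic forms \cite[Chapter 4]{hs}, the same is true of a constituent of $f_i^*\Pi$. Its Arthur parameter is $\Psi_i$, by the theorem of Jacquet and Shalika. Now apply \cite[Theorem 1.5.2]{ar} and Proposition \ref{split}.
\end{proof}

Let $\dot F$ be totally real. Call an integral infinitesimal character $\lambda$ \emph{very regular} if, at each real place, the eigenvalues of each $r_i(\lambda)$ differ pairwise by at least $2$.

\begin{pro}\label{m1}
Fix a very regular $\lambda$, a finite place $u$ of $\dot E$, and a near equivalence class $C$. The cuspidal representations of $G(\bA_{\dot E})$ in $C$ that have infinitesimal character $\lambda$ and are Steinberg at $u$, if there are any, form one restricted product of tempered local packets. Each has multiplicity one.
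\end{pro}

\begin{proof}
Let $\Psi_i$ be the Arthur parameter obtained by pullback along $f_i$. The gaps in $\lambda$ make it generic. Its component at $u$ has constituents of dimensions $7$ and $1$, and $0$ is not an eigenvalue of $r_i(\lambda)$. So $\Psi_i$ is cuspidal. It is tempered everywhere \cite{cl,ca}, and the real components of our representations are discrete series. The component at $u$ also shows that $\Psi_i$ is not induced from a quadratic extension.

Let $\omega\neq1$ be a character of the compact group
\[
G(\bA_{\dot E})/G(\dot E)f_1(\SO_8(\bA_{\dot E}))\simeq\bA_{\dot E}^\times/\dot E^\times\bA_{\dot E}^{\times2}.
\]
Twisting by $\omega$ replaces $\Psi_2$ by $\Psi_2\otimes\omega$, so it changes $C$. For cusp forms $\phi,\phi'$ in $C$, the function
\[
g\longmapsto\int_{[\SO_8]}\phi(f_1(h)g)\overline{\phi'(f_1(h)g)}\,dh
\]
on this compact group therefore has no non-constant Fourier coefficient. Thus pullback to $\SO_8$ is injective on the forms in $C$.

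In Arthur's multiplicity formula, each member of the packet of $\Psi_1$, taken modulo $\theta$ at every place, occurs at most twice. Since $\theta\lambda\ne\lambda$, it occurs at most once with infinitesimal character $\lambda$. This gives multiplicity one.

Now place at $u$ the Euler--Poincar\'e function \cite{kot}. Its proper endoscopic transfers vanish, and among unitary representations it detects only the trivial and Steinberg representations. The trace formula is then stable. By Proposition \ref{split}(b) and its real analogue, multiplicities are constant on products of local packets. By Proposition \ref{split}(c), two different products would produce one member of the packet of $\Psi_1$ twice.
\end{proof}

\section{Construction of $L$-packets for $G$}\label{s5}

\begin{lm}\label{pos}
Let $\fX$ be a finite set of $\sigma$-invariant tempered parameters. Let $m$ be a stable admissible sum with nonnegative coefficients such that $\BC(m)\in\bigoplus_{\psi\in\fX}\widetilde D_\psi$. Then $m$ is a finite sum of tempered characters, and
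\[
m=m_\el+\sum_\vp b_\vp\Ind\Sigma_\vp,\qquad b_\vp\geq0.
\]
Here $\BC(m_\el)$ is the elliptic part of $\BC(m)$. If a constituent of $\Ind\Sigma_\vp$ occurs in $m$, then $b_\vp>0$ and $\vp_E\in\fX$.
\end{lm}

\begin{proof}
Let $MN$ be a parabolic subgroup, $a$ a strictly contracting element of the split center of $M$, and $K_M\subset M(F)$ a small compact open subgroup. The elements of $a^{3n}K_M$ are norms. Casselman's character formula and its twisted form express the trace of $a^{3n}$ on the normalized Jacquet module $m_N^{K_M}$, for large $n$, through the exponents of the tempered representations in $\BC(m)$. So this trace is bounded in $n$. It is a sum of $n$-th powers with positive coefficients, so all eigenvalues have absolute value at most $1$. By Casselman's criterion, $m$ is tempered.

Decompose $m$ by (P1). Then $b_\vp$ is the average of the coefficients of the constituents of $\Ind\Sigma_\vp$. Evaluating on cuspidal functions and using (P4) identifies $\BC(m_\el)$ and shows that $m_\el$ is finite. By \eqref{bcind}, the sum $\sum b_\vp w_{\vp_E}$ is supported on $\fX$. Since $b_\vp\geq0$, it follows that $\vp_E\in\fX$ whenever $b_\vp>0$. There are finitely many such $\vp$.
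\end{proof}

\begin{pro}\label{packets}
The discrete series of $G(F)$ is partitioned into finite sets $\Pi$, with characters $\Theta_\Pi=\sum_{\pi\in\Pi}n_\pi\pi$ and positive integers $n_\pi$, such that:
\begin{itemize}
\item[(a)] the $\Theta_\Pi$ are a basis of the stable elliptic characters;
\item[(b)] $\BC(\Theta_\Pi)=w_{\psi(\Pi)}$, and $\Pi\mapsto\psi(\Pi)$ is injective;
\item[(c)] $\Pi$ has exactly one generic member, and its coefficient is $1$.
\end{itemize}
\end{pro}

\begin{proof}
Take $\dot F$ totally real, and fix a split finite place $u$. Let $f_v$ be a cuspidal function with a nonzero stable orbital integral. By (P4), it is the transfer of a cuspidal $\tf_v$.

By weak approximation, choose a strongly regular $\delta\in\tG(\dot F)$ whose norm $\gamma$ is elliptic at $u$ and at infinity and has $SO_\gamma(f_v)\neq0$. Choose a very regular $\lambda$ whose finite-dimensional representation has nonzero trace at $\gamma$. Use Euler--Poincar\'e functions at $u$ and at infinity, the latter with these coefficients. Elsewhere use transfers of nonnegative functions that are nonzero at $\delta$. Shrinking the support at one further split place leaves only the stable class of $\gamma$ on the geometric side. The proper endoscopic terms vanish because of $u$. Thus
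\[
I^{\tG}_\disc(\tf)=I^G_\disc(f)\neq0.
\]

Choose a class $C$ with nonzero contribution. The representations that contribute are discrete and Steinberg above $u$, hence cuspidal. Proposition \ref{m1} shows that each $\sigma$-invariant one has a space stable under complex conjugation. The action of $\sigma$ commutes with conjugation, so its twisted character is the real one. Fix the components at the split places, and let $V$ be a large finite set of inert places containing $v$. The comparison becomes
\begin{equation}\label{comp}
\BC(\mathbf m)=\bigotimes_{y\in V}w_{\psi_y},\qquad w_{\psi_v}(\tf_v)\ne0.
\end{equation}
Here $\mathbf m$ is an admissible sum on $\prod_{y\in V}G(\dot F_y)$, stable in each variable, with nonnegative integer coefficients.

Evaluate all variables but one on characteristic functions of small compact open subgroups, as (P2) allows. Lemma \ref{pos} confines the remaining components to a finite set independent of these subgroups. So $\mathbf m$ is finite. We may now apply $\Wh$ at all $y\ne v$. By \eqref{whw}, this gives a stable $m$ with nonnegative integer coefficients and $\BC(m)=w_{\psi_v}$.

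Since $w_{\psi_v}(\tf_v)\ne0$, the character $w_{\psi_v}$ is not induced. By \eqref{bcind} and Lemma \ref{pos}, $m$ consists of discrete series. Moreover $m(f_v)\neq0$ and $\Wh(m)=1$.

As $f_v$ varies, these $m$ span the stable elliptic characters. By (P4), $m$ is determined by $\psi_v$, and different $\psi_v$ give orthogonal characters. Being nonnegative, these have disjoint supports. A pseudo-coefficient of a discrete series is nonzero at $1$, so it has a nonzero stable orbital integral. Hence the supports cover the discrete series.
\end{proof}

We call these sets \emph{discrete packets}, and we call $[\psi(\Pi)]$ the class of $\Pi$. For non-discrete tempered $\vp$, let $\Pi_\vp$ be the set of constituents of $\Ind\Sigma_\vp$, and call $[\vp_E]$ its class.

\section{Integrality of endoscopic characters}\label{s6}

Throughout this section $(\vp,s)$ is an elliptic pair with $s$ of order $\ell$, and $H=H_\ell$. The group $A\subset S_\vp$ is either $\langle s\rangle$ or a subgroup $(\ZZ/\ell)^2$ containing $s$. We take $\dot F$ totally complex with at least four complex places.

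We need one place where the theorem is known. Let $u$ be inert and unramified, of large residue characteristic. A depth zero character in general position of the unramified torus $T_\ell$ gives a parameter $\vp_u$ with $S_{\vp_u}\simeq(\ZZ/\ell)^2$. Its packet consists of supercuspidal representations, is stable \cite{dr}, and satisfies \eqref{eci} \cite{ka1}. On $H$ these depth zero packets are the usual ones \cite[\S14]{dr}. As the residue field is large, we may avoid any fixed finite list of nontrivial multiplicative relations among the conjugates of the character.

\subsection{A globalization}

\begin{lm}\label{glob}
There are such a place $u$, an embedding $A\subset S_{\vp_u}$, a near equivalence class $c$ for $G$, and cuspidal representations $\eta_a$ of $H^+(\bA_{\dot F})$ for $a\in A\smallsetminus\{1\}$, with the following properties.
\begin{itemize}
\item[(a)] At $v$ and $u$, the representation $\eta_a$ corresponds to $(\vp,a)$ and $(\vp_u,a)$.
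\item[(b)] The $\eta_a$ represent, without repetition, the cuspidal representations of $H^+$ that map to $c$, modulo twists through $\nu$. Moreover $|X(\eta_a)|=|A|/\ell$.
\end{itemize}
If $A=\langle s\rangle$, we may require $\eta_s$ to be a discrete series at a given finite set of inert places containing $v,u$, and unramified at all other inert places.
\end{lm}

\begin{proof}
Suppose first that $A=\langle s\rangle$. Globalize the central characters by prescribing them on the local units. The resulting unramified twists are absorbed by $\nu$. The simple trace formula for $\GL_n$ then gives $\eta_s$ with the required components, and with twisted Steinberg components above one split place $z$.

\textbf{Case $A=\ZZ/3$.} Write $\eta_s=(\Sigma,\chi)$ and put $\eta_{s^{-1}}=\eta_s^\vee$. Because of $z$, the base change $\Sigma_{\dot E}$ is cuspidal and has no self-twist. If $(\Sigma',\chi')$ maps to $c$, then \eqref{r1} shows that $\Sigma'_{\dot E}\chi'$ is $\Sigma_{\dot E}\chi$ or its dual. In the first case, applying $\sigma$ shows that $\chi'/\chi$ is $\sigma$-invariant. After a twist, $\chi'=\chi$ and $\Sigma'=\Sigma\otimes\omega_{\dot E/\dot F}^k$ \cite{ac}, which is again a twist through $\nu$. The second case gives $\eta_s^\vee$. The two are distinguished at $u$.

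\textbf{Case $A=\ZZ/2$.} Write $\eta_s=(\pi_0,\pi_1)$, and let $\pi_2,\pi_3$ be the conjugates of $\pi_1$. Over $\dot E$, the four $\Ad\pi_i$ are cuspidal because of $z$, and distinct because of $u$. By \cite{ra}, the products $\pi_i\boxtimes\pi_j^\vee$ for $i\neq j$ are cuspidal. They have no quadratic self-twist, again because of $z$.

Let $(\pi_0',\pi_1')$ map to $c$. Compare the two summands in \eqref{r1} and take their exterior squares. Since only $\Ad\pi_0$ is $\sigma$-invariant, we get $\Ad\pi_i'=\Ad\pi_i$ over $\dot E$. For $i=0$ this descends to $\dot F$ by self-duality. Multiplicity one for $\SL_2$ \cite{ra} makes $\pi_i'$ a twist of $\pi_i$. After twisting through $\nu$, we have $\pi_0'=\pi_0$ and $\pi_1'=\pi_1\chi$ with $\chi^2=1$. Then $\chi$ is a self-twist of $\pi_0\boxtimes\pi_1^\vee$, so $\chi=1$.

\textbf{Case $A=(\ZZ/\ell)^2$.} Globalize the torus $T_\ell$ of Section \ref{tori}, with cyclic splitting field $L$, and take $u$ inert in $L$. Choose a unitary Hecke character of $T_\ell$ with the prescribed components at $v$ and $u$, and with linearly independent weights at four complex places. Its parameter $\dot\vp$ maps $W_L$ onto a Zariski dense subgroup of $\hT_\ell$, so the centralizer of $\dot\vp$ is $A$. Each pair $(\dot\vp,a)$ gives a monomial cuspidal $\eta_a$ with $|X(\eta_a)|=\ell$.

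Let $\eta'$ map to $c$. Over $L$, the class $r_1(c)$ is a sum of Hecke characters, no ratio of which has finite order greater than $1$. By \eqref{r1}, with exterior squares if $\ell=2$, the factors of $\eta'$ become sums of characters over $L$. So $\eta'$ is monomial \cite{ac}, with a parameter $\dot\vp'$ mapping $W_L$ to $\hT_\ell$.

The Zariski closure of $(\dot\vp,\dot\vp')(W_L)$ is a group that surjects onto the first factor and lies in the union of the graphs of the Weyl group elements. It is therefore one such graph. After conjugation, the parameters agree on $W_L$ and differ by a class in $H^1(L/\dot F,\hT_\ell)$. This group vanishes, because a generator of the Galois group has no fixed vector on the Lie algebra of $\hT_\ell$. Thus $\dot\vp'\simeq\dot\vp$, and $\eta'$ is a twist of some $\eta_a$.
\end{proof}

The stable trace formula of $H$ is the restriction of the trace formula of $H^+$ \cite{ll,hs}. Indeed, stable orbital integrals on $H$ are orbital integrals on $H^+$, and both groups have Tamagawa number $\ell$. Poisson summation along $\nu$ gives
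\begin{equation}\label{sh}
S^H_\disc(h)=\sum_\eta|X(\eta)|^{-1}\,\eta|_H(h),
\end{equation}
provided that $h_u$ is cuspidal and detects only supercuspidal packets. Here $\eta$ runs over cuspidal representations modulo twists.

\subsection{Consequences}

\begin{pro}\label{int}
There is a stable finite sum $B$ such that, for every character $\chi$ of $A$,
\begin{equation}\label{mchi}
m_\chi=B+\frac1{|A|}\sum_{a\neq1}\chi(a)\Theta_{\vp,a}
\end{equation}
has nonnegative integer coefficients and is supported on packets of class $[\vp_E]$.
\end{pro}

\begin{proof}
Extend $\chi$ to $S_{\vp_u}$, and let $f_{u,\chi}$ be a normalized matrix coefficient of the corresponding supercuspidal representation $\pi_{u,\chi}$. By \eqref{eci} at $u$ and (P4), its stable orbital integrals do not depend on $\chi$. The only elliptic pairs it detects are the $(\vp_u,a)$, with value $\chi(a)$. By Lemma \ref{glob} and \eqref{sh}, the $c$-part of the stabilized trace formula is
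\[
I^G_c(f_{u,\chi}f^u)=S^G_c(f_{u,\chi}f^u)+\frac1{|A|}\sum_{a\ne1}\chi(a)\prod_{y\ne u}\eta_{a,y}(f_y^H).
\]
The left side counts cuspidal representations with component $\pi_{u,\chi}$. The first term on the right is stable and independent of $\chi$.

Read this as an identity between coefficients of irreducible characters at a large finite set of places. At each $y\neq v,u$ in this set, add up the coefficients of the finitely many generic representations that occur in the transfers of the $\eta_{a,y}$. By \eqref{wh1}, each transfer gives $1$. At complex places this holds because the transfer is a principal series. We obtain \eqref{mchi}, with $B$ a stable admissible sum.

It remains to locate the component at $v$ of a cuspidal $\dot\pi$ counted above. Let $f_u$ be the sum of the matrix coefficients over the whole packet at $u$. Its proper transfers vanish. By (P4), it is the transfer of some $\tf_u$ whose transfers to $H_2$ and $H_3$ vanish. At the other places $y\neq v$, take transfers that have nonnegative trace on unitary representations and positive trace on $\dot\pi_y$. This is possible by (P2).

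Let $C$ be the base change of $c$. Then $I^{\tG}_C(\tf)=\sum_{c'\mapsto C}I^G_{c'}(f)$. As a distribution at $v$, the right side is stable, has nonnegative coefficients, and contains $\dot\pi_v$. By \eqref{r1} and \cite{ac,ra}, Lemma \ref{loc} applies to $C$. So the left side is supported on $[\vp_E]$. Lemma \ref{pos} and Proposition \ref{packets} place $\dot\pi_v$ in one of the finitely many packets of that class.
\end{proof}

\begin{pro}\label{twsupp}
If $\ell=2$, the transfer of $(\vp,s)$ from $H$ to $\tG$ lies in $\bigoplus_{\psi\in[\vp_E]}\widetilde D_\psi$. If $\ell=3$, it involves only non-discrete $\psi$.
\end{pro}

\begin{proof}
Use Lemma \ref{glob} with $A=\langle s\rangle$. Make $\eta_s$ discrete at the inert places where the twisted datum ramifies or the residue characteristic is small. By (P4), choose a cuspidal $\tf_u$ whose transfer to $H$ detects only the packet of $\eta_{s,u}$ and whose other two transfers vanish. Let $C$ be the class obtained from $\eta_s$.

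Only $\eta_s$ contributes to the endoscopic side of $I^{\tG}_C$. For $\ell=2$ this is Lemma \ref{glob}. For $\ell=3$ the same proof applies with the fixed character $b$ inserted. The dual alternative is excluded by choosing $\vp_u$ so that $\Sigma_{\dot E,u}$ is not a twist of its dual.

The local transfers of $\eta_s$ are nonzero. This follows from (P4) at the discrete places, from the fundamental lemma at the other inert places, and from \eqref{wh1} at the split places. So the transfer at $v$ is a combination of local components of $I^{\tG}_C$, and Lemma \ref{loc} applies. For $\ell=3$, the representation $r_1\psi$ contains a sum $\mu\oplus\mu^{-1}$ of characters, so $\psi$ is not discrete.
\end{proof}

\section{LLC for ${}^3D_4$}\label{s7}

\subsection{Internal structure of $L$-packets}

\begin{thm}\label{main}
Let $F$ be any finite extension of $\mathbb Q_p$, and let $G$ be an adjoint group of type ${}^3D_4$ over $F$. There are a surjective finite-to-one map $\mathcal L:\Pi(G)\to\Phi(G)$ and bijections
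\[
\Irr(\cS_\vp)\longrightarrow\Pi_\vp,\qquad\rho\longmapsto\pi_\rho,
\]
with the following properties.
\begin{itemize}
\item[(i)] They preserve temperedness and discreteness. They are compatible with twisting by characters, tempered parabolic induction, and the Langlands classification.
\item[(ii)] For tempered $\vp$, the only generic member of $\Pi_\vp$ is $\pi_{\mathbf 1}$.
\item[(iii)] The characters $\Theta_{\vp,1}=\sum_\rho\dim\rho\cdot\pi_\rho$, for tempered $\vp$, are a basis of the stable tempered virtual characters.
\item[(iv)] The identity \eqref{eci} holds for all tempered $\vp$ and all semisimple $s\in S_\vp$.
\item[(v)] For tempered $\vp$, we have $\BC(\Theta_{\vp,1})=w_\psi$ for some $\psi$ with $r_i\psi\simeq r_i\vp_E$ for $i=1,2,3$.
\end{itemize}
These properties determine $\Pi_\vp$ and its parameterization unless $\vp$ is discrete with $S_\vp=1$. The remaining singleton packets are determined up to permutations preserving $[\vp_E]$.
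\end{thm}

\subsection{Proof of Theorem \ref{main}}
The Langlands classification reduces us to tempered parameters. We distinguish three cases.

\medskip
\textbf{Case I: $\vp$ is not discrete.} If $s\in S_\vp^\circ$, then descent to $M$ gives $\Theta_{\vp,s}=\Ind\Sigma_\vp$. Suppose that $s\notin S_\vp^\circ$. By Lemma \ref{rgp}, $(\vp,s)$ is an elliptic pair and $\cS_\vp=\langle s\rangle$ has order $\ell$. Put $d=|\det(1-s\mid\mathfrak a_M)|$, so that $\|\Theta_{\vp,s}\|^2=\ell d$.

Choose $t\ne1$ in $(S_\vp^\circ)^s$, and apply Proposition \ref{int} to $A=\langle s,t\rangle$. For $0<k<\ell$, every element of $s^k\langle t\rangle$ is conjugate to $s^k$. If $\chi(t)=1$ and $\chi'(t)\ne1$, we find that
\[
m_\chi-m_{\chi'}=\frac1\ell\Bigl(\Ind\Sigma_\vp+\sum_{k=1}^{\ell-1}\chi(s^k)\Theta_{\vp,s^k}\Bigr)
\]
is integral. Let $y_\chi$ be its projection to the span of $\Pi_\vp$. Its coefficients sum to $|R_\vp|/\ell$, so $|R_\vp|=\ell$ and $y_\chi\neq0$. By (P1), the projection of $\Theta_{\vp,s^k}$ has $|\cdot|_0^2\le\ell$. Hence
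\[
\ell\le\sum_\chi|y_\chi|_0^2\le\frac1\ell\bigl(\ell+(\ell-1)\ell\bigr)=\ell.
\]
Equality shows that $\Theta_{\vp,s^k}$ equals its projection and that the $y_\chi$ are the members of $\Pi_\vp$. Fourier inversion gives \eqref{eci}, and \eqref{wh1} gives (ii). We show below that $R_\vp=1$ when $\cS_\vp=1$.

\medskip
\textbf{Case II: $\vp$ is discrete and $S=S_\vp\ne1$.} We first show that all $\Theta_{\vp,s}$ with $s\ne1$ lie in the span of one discrete packet $\beta(\vp)$, of class $[\vp_E]$.

Suppose that $S$ is abelian of rank at most $2$, and take $A=S$. For $\chi\neq1$, the character $m_\chi-m_1$ is integral and elliptic, with $\|\cdot\|^2=2$ by (P4). By Lemma \ref{rgp}, it involves exactly two representations, both discrete series. They lie in one packet, because $m_\chi-m_1$ is orthogonal to every $\Theta_\Pi$. Two such differences have inner product $1$, so the packet is independent of $\chi$. The differences span the same space as the $\Theta_{\vp,s}$.

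For the other groups $S$, Lemma \ref{gal}(a),(c) shows that no non-discrete packet has class $[\vp_E]$, and that at most one discrete packet does. Proposition \ref{int} with $A=\langle s\rangle$ proves the claim.

We have now located the transfer of every elliptic pair. Let $\Pi$ be any discrete packet, and put $N=\sum n_\pi^2$. By (P4), its span has the orthogonal basis consisting of $\Theta_\Pi$ and the $\Theta_{\vp,s}$, where $\beta(\vp)=\Pi$ and $s$ runs over the nontrivial classes of $S_\vp$. The generic member $\pi_0$ has coefficient $1$ in each basis vector, by \eqref{wh1} and Proposition \ref{packets}(c). Parseval's identity for $\pi_0$ and the class equation give
\begin{equation}\label{count}
1=\frac1N+\sum_{\beta(\vp)=\Pi}\Bigl(1-\frac1{|S_\vp|}\Bigr).
\end{equation}
Each term of the sum is at least $1/2$. Therefore $\beta$ is a bijection onto the discrete packets with more than one member, and $N=|S|$ for $\Pi=\beta(\vp)$.

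Put $\Pi_\vp=\beta(\vp)$ and $\Theta_{\vp,1}=\Theta_{\Pi_\vp}$. For $\pi\in\Pi_\vp$, let $\xi_\pi(s)$ be the coefficient of $\pi$ in $\Theta_{\vp,s}$. Now $\|\Theta_{\vp,s}\|^2=|\Cent(s,S)|$ for every $s$, including $s=1$. So the $\xi_\pi$ are an orthonormal basis of the class functions on $S$, with $\xi_\pi(1)>0$ and $\xi_{\pi_0}=1$. It remains to prove that they are virtual characters.

Let $A\subset S$ be nontrivial and elementary abelian of rank at most $2$. In \eqref{mchi}, the part of $B$ supported on $\Pi_\vp$ is $x|A|^{-1}\Theta_{\vp,1}$ for some scalar $x$. Thus $\xi_\pi|_A$ becomes a character when its value $n_\pi$ at $1$ is replaced by $xn_\pi$. Taking $\pi=\pi_0$ shows that $x$ is an integer congruent to $1$ modulo $|A|$. The change is therefore an integral multiple of the regular character, and $\xi_\pi|_A$ is a virtual character.

Unless $S=(\ZZ/2)^3$, Lemma \ref{gal}(b) shows that these $A$ are all the nontrivial elementary subgroups of $S$. Brauer's characterization of characters then applies. If $S=(\ZZ/2)^3$, the packet has eight members and $N=8$, so $n_\pi=1$. The values of $\xi_\pi$ are odd integers whose squares sum to $8$, so they are $\pm1$. On each subgroup of order $4$, the function $\xi_\pi$ is a virtual character of degree and norm $1$, hence a homomorphism. So it is a homomorphism on $S$.

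Thus $\pi\mapsto\xi_\pi$ is a bijection onto $\Irr(S)$ satisfying (ii) and \eqref{eci}.

We can now finish Case I. If $R_\vp\neq1$, the span of $\Pi_\vp$ contains a nonzero elliptic character, which is orthogonal to the stable ones. By (P4), the transfer of some elliptic pair meets $\Pi_\vp$. By the above, this pair has parameter $\vp$, so $\cS_\vp\ne1$.

\medskip
\textbf{Case III: $\vp$ is discrete and $S_\vp=1$.} Then $\vp_E$ is discrete, since an automorphism of order $3$ of a nontrivial torus has nontrivial fixed points.

Likewise, a singleton discrete packet $\Pi$ has $\psi=\psi(\Pi)$ discrete. Suppose otherwise. Since $\|w_\psi\|^2=1$, (P1) shows that $\widetilde D_\psi$ is a line. The $R$-group over $E$ has order $|\Pi_\psi|$, a power of $2$, so the twisted $R$-group contains an element $r$ of order $3$. The character $\Theta_r$ is nonzero on the generic constituent, so it spans this line. Then $\|w_\psi\|^2=|\det(1-r)|\geq3$, a contradiction.

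Let $\fX$ be the set of $\sigma$-invariant members of a discrete class. Let $\mathcal P$ be the set of discrete packets of that class, and let $e$ be the number of elliptic pairs $(\vp,s)$ with $s$ of order $2$ and $\vp_E\in\fX$. Then
\[
\sum_{\psi\in\fX}|\Pi_\psi^\sigma|\ \le\ |\mathcal P|+e\ \le\ \sum_{\Pi\in\mathcal P}|\Pi|\ \le\ \sum_{\Pi\in\mathcal P}\|\Theta_\Pi\|^2\ =\ \sum_{\Pi\in\mathcal P}|\Pi_{\psi(\Pi)}^\sigma|.
\]
The first inequality follows from (P4) for $\tG$ and Propositions \ref{packets} and \ref{twsupp}. The second follows from Case II. Every $\Pi_\psi^\sigma$ contains the generic member, so the injection $\mathcal P\to\fX$ is onto. By Lemma \ref{gal}(a), we obtain a bijection
\[
\gamma:\{\vp:\vp_E\in\fX\}\longrightarrow\mathcal P,\qquad\psi(\gamma(\vp))=\vp_E.
\]

Within this class, $\beta$ matches the parameters having $S_\vp\ne1$ with the packets that are not singletons. For $S_\vp=1$, define $\Pi_\vp$ to be the first singleton in the sequence
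\[
\gamma(\vp),\quad(\gamma\beta^{-1})\gamma(\vp),\quad(\gamma\beta^{-1})^2\gamma(\vp),\quad\dots
\]
Since the sets are finite and the maps are injective, the sequence reaches a singleton. This defines a bijection onto the singletons of $\mathcal P$.

\medskip
All tempered representations have now been assigned. Property (iii) follows from (P1) and Proposition \ref{packets}(a). Property (v) follows from \eqref{bcind} and the preservation of classes. Transfer and base change commute with twisting by characters, so $\beta$, $\gamma$ and the parameterizations do too. The uniqueness statement follows from (i) and (iii)--(v). \qed

\subsection{The simply connected group}
Let $G_{\mathrm{sc}}=\Spin_8^E$. Its center is $\ker(N:\Res\mu_2\to\mu_2)$, which has no nontrivial $F$-point. So $G_{\mathrm{sc}}(F)$ is a normal subgroup of $G(F)$, with quotient
\[
\ker(N:E^\times/E^{\times2}\to F^\times/F^{\times2}).
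\]
This quotient is trivial for odd $p$, and has order $4^{[F:\mathbb Q_2]}$ for $p=2$.

\begin{cor}
Restriction induces a surjective finite-to-one map $\Pi(G_{\mathrm{sc}})\to\Phi(G_{\mathrm{sc}})$ that preserves temperedness and discreteness. Each tempered fiber is the support of a stable character. For odd $p$, the packets and $S$-groups are those of Theorem \ref{main}.
\end{cor}

\begin{proof}
By Tate duality, $H^2(W_F,Z)=0$, and $H^1(W_F,Z)$ is the character group of the quotient above. So parameters of $G_{\mathrm{sc}}$ lift to $G$, uniquely up to this group. By Clifford theory the same holds for irreducible representations. Now use Theorem \ref{main}(i) and restrict $\Theta_{\vp,1}$.
\end{proof}

\subsection{An example}
Let $p=2$, and let $\chi$ be a character of $E^\times/F^\times$ of order $4$. Let $(\vp,s)$ correspond to the representation $\mathrm{St}_3\boxtimes\chi$ of $H_3^+$. The centralizer of $s$ is $\langle s\rangle$, so $\vp$ is discrete and $S_\vp$ is $\ZZ/3$ or $S_3$. By the proof of Lemma \ref{gal}(c), the second option would make $\chi^2$ invariant under $\sigma$, and hence trivial. So $\Pi_\vp=\{\pi_{\mathbf 1},\pi_\rho,\pi_{\bar\rho}\}$.

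Since $T'[2]=Z$, the character $\chi^2$ defines a quadratic character $\omega$ of $G(F)$. The contragredient of $\mathrm{St}_3\boxtimes\chi$ is its twist by $\chi^2$, so $\Theta_{\vp,s^{-1}}=\Theta_{\vp,s}\otimes\omega$. By \eqref{eci},
\[
\pi_{\mathbf 1}\otimes\omega\simeq\pi_{\mathbf 1},\qquad\pi_\rho\otimes\omega\simeq\pi_{\bar\rho}.
\]
On $\Spin_8^E(F)$, the generic member therefore becomes reducible, while the two non-generic members have the same restriction.

\end{document}
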